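\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Invariant measures with bounded Gaussian density\\ for non-integrable NLS equations}
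\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation on the circle with an arbitrary analytic nonlinearity $f(|u|^2)u$ and no external parameters, the quintic equation being the basic example. For every large $s$ we construct an invariant measure with bounded density with respect to the Gaussian measure with Cameron--Martin space $H^s$. It is carried by a compact set of small solutions, on which the Radon--Nikodym derivatives of the transported Gaussian measure are bounded uniformly in time, and on which every absolutely continuous distribution of initial data converges to an equilibrium. To prove this we conjugate the flow to a family of rotations of infinite-dimensional tori, by a map which changes the Gaussian measure only by a bounded factor.
\end{abstract}

\tableofcontents

\section{Introduction}

A Hamiltonian system with finitely many degrees of freedom preserves the Liouville measure, and the statistical study of its orbits rests on this fact. For a PDE there is no Liouville measure. One has instead a scale of mutually singular Gaussian measures $\mu_s$, formally given by $\exp(-\|u\|_{H^s}^2)\,du$. The known way of making $\mu_s$ invariant is to complete $\|u\|^2_{H^s}$ to a conservation law and to use the lower order terms as a density. An integrable equation has infinitely many such laws. For a non-integrable one the list stops at the energy, whose Gibbs measure lives on rough functions and gives no weight to classical solutions.

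This leaves a basic question open: \emph{can a non-integrable Hamiltonian PDE have an invariant measure which is absolutely continuous with respect to $\mu_s$, for $s$ above the level of the energy?} The lack of invariant measures on smooth phase spaces was pointed out by Bourgain \cite{B00}. Huang and Kuksin, discussing generic Hamiltonian perturbations of KdV, call their construction ``difficult, probably impossible'' \cite[Section 4.5]{HK}. The purpose of this paper is to answer the question affirmatively for the nonlinear Schr\"odinger (NLS) equation on the circle.

\subsection{Main results}

We allow any analytic nonlinearity $f(|u|^2)u$, of either sign, and we add no potential or other parameter. Leaving the precise statements to Section \ref{setup}, our first result is the following.
\begin{quote}
\emph{For every large $s$ the NLS equation has an invariant probability measure with bounded density with respect to $\mu_s$.}
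\end{quote}
The measure lives on a compact invariant set, on which we can describe the evolution of random data for all times.
\begin{quote}
\emph{On this set the transported Gaussian measure stays within a fixed factor of the initial one, and it converges as $t\to\pm\infty$.}
\end{quote}
If the nonlinearity contains a cubic term, a Gaussian datum of small amplitude belongs to the set with probability close to one.

\subsection{Context and background}

Gibbs measures for NLS were constructed by Lebowitz, Rose and Speer \cite{LRS} and shown to be invariant by Bourgain \cite{B94}. Invariant measures which are absolutely continuous with respect to smoother Gaussian measures are known for integrable equations, such as the cubic NLS \cite{Z} and the Benjamin--Ono equation \cite{TV}. Without integrability, invariant measures on smooth functions arise as inviscid limits of damped and driven equations \cite{KS,Sy}, or from single invariant tori. The former are not known to have a density with respect to a Gaussian measure.

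Tzvetkov \cite{T} showed that $\mu_s$ may at least be \emph{quasi-invariant}, in the sense that its image at each time is equivalent to it. For the quintic NLS on the circle see \cite{PTV,Kn}. The bounds on the densities obtained in this way deteriorate with time. They give neither an invariant measure nor a limit as $t\to\infty$.

Our approach is through KAM theory. With a convolution potential as a source of parameters, Bourgain \cite{B05} constructed tori on which all modes are excited, and Cong \cite{C} lowered the decay of the actions to $\exp(-\log^{a}|n|)$, $a>2$. Biasco, Corsi, Gentile and Procesi \cite{BCGP} proved that for most potentials such tori contain most small Gevrey data, with respect to a product measure. A sample of $\mu_s$, however, decays only polynomially, and for this decay a well-chosen Diophantine potential can even rule out tori close to the linear ones \cite{TL}. Without parameters, after the finite-dimensional tori of Kuksin and P\"oschel \cite{KP}, infinite-dimensional tori were found by Bernier, Gr\'ebert and Robert \cite{BGR}, and full-dimensional ones by Bernier and Procesi \cite{BP}. These results require a cubic term, and the actions in \cite{BP} decay super-exponentially. For random Sobolev data, stability is known over long but finite times \cite{B00b,BFG}.

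\subsection{Outline of the paper}

In Section \ref{nf} we remove, by a convergent transformation, all the monomials which are far from resonance for the linear equation. The Hessian of the resulting nonlinearity is a multiple of the Hessian of the mass plus a matrix with summable entries. This property survives the later steps and controls the twist. In Section \ref{norms} we introduce domains attached to cells in the space of the actions. In Section \ref{step} we carry out one step of a KAM iteration, which changes only finitely many actions, and we estimate its effect on the Gaussian measure. In Section \ref{measure} we show that most cells survive and we pass to the limit. The statistical consequences are drawn in Section \ref{stat}.

\subsection{Methods and tools}

We impose no Diophantine condition. We measure the perturbation by the $\ell^p$ quasi-norm of its harmonics, with $p$ small, and we simply postpone the harmonics which are resonant on the current cell. If each harmonic is resonant with probability $\theta$, the postponed part is typically smaller than the whole by a factor $\theta^{1/p}$, however many harmonics there are. This is why polynomial decay is enough. Fractional powers play a similar role in the work of Aizenman and Molchanov \cite{AM}.

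The other ingredients have the following ancestry. The iteration on shrinking domains is Arnold's \cite{A}. The preliminary elimination is of the kind used by Koch \cite{Ko}. The control of coefficients along diagonals is a simple relative of the T\"oplitz conditions of \cite{EK,BP}. That resonances among high modes are paid for by the smallness of those modes is used in \cite{B00b,BFG}. Resonant sets are estimated by Fubini's theorem in a single coordinate, as in \cite{B05,BCGP}, and the change of variables in Section \ref{nf} is justified by Galerkin approximation, as in \cite{T,PTV}. No result of these papers is needed in the proofs.

\subsection{Conclusions}

As far as we know, these are the first invariant measures with a density with respect to a smooth Gaussian measure for a non-integrable NLS equation. The results concern small solutions, and the threshold for $s$ is large and not optimized. We make no claim about the dynamics outside the invariant set.

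\section{Set up and main results}\label{setup}

Consider
\begin{equation}\label{nls}
\ii u_t=-u_{xx}+f(|u|^2)u,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $f$ is real analytic near $0$, $f(0)=0$ and $f\not\equiv0$. Write $V(y)=\int_0^yf=\kappa y^q+O(y^{q+1})$, with $\kappa\ne0$ and $q\ge2$. The quintic equation has $q=3$. We identify $u$ with the sequence $(u_n)$ of its Fourier coefficients, and we denote by $\Phi_t$ the local flow of \eqref{nls} near the origin of $H^{s-1}$.

Set $\jap n=(1+n^2)^{1/2}$. For $\e>0$ let $\mu=\mu_{s,\e}$ be the law on $H^{s-1}$ of
\[
\e\sum_{n\in\Z}\frac{g_n}{\jap n^s}\,e^{\ii nx},
\]
where the $g_n$ are independent complex variables with density $\pi^{-1}e^{-|g|^2}$. Thus $\mu_s=\mu_{s,1}$.

\subsection{Invariant measures}

\begin{theorem}\label{main}
There is an absolute constant $s_0$ with the following property. For every $f$ as above, every $s\ge s_0$ and all $\e,\delta>0$ there are a compact set $\KK\subset\{\|u\|_{H^{s-1}}\le\delta\}$ with $\mu(\KK)>0$ and a Borel function $\varrho:\KK\to[e^{-\delta},e^{\delta}]$ such that
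\begin{enumerate}
\item the solutions with data in $\KK$ are global, and $\Phi_t(\KK)=\KK$ for all $t$;
\item the measure $\varrho\,\mathbf 1_\KK\,\mu$ is invariant under $\Phi_t$;
\item $e^{-2\delta}\mu(A)\le\mu(\Phi_tA)\le e^{2\delta}\mu(A)$ for all Borel sets $A\subset\KK$ and all $t\in\R$.
\end{enumerate}
If $f'(0)\ne0$ and $\e\le\e_0(f,s,\delta)$, one can moreover achieve $\mu(\KK)\ge1-2\delta$.
\end{theorem}

\begin{rmk}
For $f'(0)=0$ we claim only positive measure. In the quintic case the lowest order normal form already exchanges energy among modes of comparable size \cite{GT}. We avoid this by working where the zero mode dominates the others, which is an event of positive probability.
\end{rmk}

\subsection{Convergence to equilibrium}

\begin{theorem}\label{equi}
The set $\KK$ can be chosen so that the following also holds. For every probability measure $m\ll\mu$ with $m(\KK)=1$ there is an invariant probability measure $m_\infty\ll\mu$ such that
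\[
\lim_{t\to\pm\infty}m(\Phi_{-t}A)=m_\infty(A)\qquad\text{for all Borel sets }A\subset\KK .
\]
\end{theorem}

\subsection{Structure of the invariant set}

We call $I_n=|z_n|^2$ the \emph{actions}, and the maps $z\mapsto e^{\ii\theta}z=(e^{\ii\theta_n}z_n)_n$ \emph{rotations}. A continuous injection $\phi$ defined on a compact set has \emph{distortion} at most $\delta$ if
\[
e^{-\delta}\mu(A)\le\mu(\phi(A))\le e^{\delta}\mu(A)
\]
for all compact, and hence all Borel, subsets $A$ of its domain. Both theorems follow from the next one.

\begin{theorem}\label{conj}
Let $s\ge s_0$ and $\e,\delta>0$. There are a compact rotation invariant set $\CC\subset H^{s-1}$ with $\mu(\CC)>0$, a continuous injection $\Xi:\CC\to\{\|u\|_{H^{s-1}}\le\delta\}$ and continuous functions $\om_n:\CC\to\R$, depending only on the actions, such that
\begin{enumerate}
\item $t\mapsto\Xi(e^{-\ii\om(z)t}z)$ solves \eqref{nls} for every $z\in\CC$;
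\item $\Xi$ has distortion at most $\delta$;
\item for every finitely supported $\nu\in\Z^\Z\setminus\{0\}$, the image of $\mu|_\CC$ under $\nu\cdot\om$ is absolutely continuous on $\R$.
\end{enumerate}
If $f'(0)\ne0$ and $\e\le\e_0(f,s,\delta)$, one can moreover achieve $\mu(\CC)\ge1-\delta$.
\end{theorem}

\begin{rmk}
The solutions in item 1 are almost-periodic in $H^{s-1}$. By item 3, almost all of them have rationally independent frequencies, one for each Fourier mode. Item 2 is the essential one for Theorem \ref{main}: a union of invariant tori may have positive measure without the conditional measures on the tori being equivalent to the Haar measures.
\end{rmk}

\subsection{Notation and infinite compositions}

We complexify the phase space, using independent variables $z_a=z_n^\iota$ with $a=(n,\iota)\in\Z\times\{\pm\}$, and we set $\bar a=(n,-\iota)$ and $I_n=z_n^+z_n^-$. A point is \emph{real} if $z_n^-=\overline{z_n^+}$. Rotations act by $z_n^\pm\mapsto e^{\pm\ii\theta_n}z_n^\pm$, and $\jap F$ is the average of a function $F$ over all of them. We use the norm $\|\cdot\|_1$ of $\ell^1$ and the norm
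\[
\|z\|_Y=\sup_a\jap n^\sigma|z_a|,\qquad\sigma=s-1/4 .
\]
Both spaces are convolution algebras. Closed balls of $Y$ are compact in $H^{s-1}$, and on them the topologies of $H^{s-1}$ and $\ell^1$ agree. Set
\[
\{F,G\}=\sum_n\{F,G\}_n,\qquad \{F,G\}_n=-\ii(\partial_n^+F\,\partial_n^-G-\partial_n^-F\,\partial_n^+G),
\]
$X_G=\{z,G\}$ and $\ad_\chi F=\{F,\chi\}$. The Hamiltonian of \eqref{nls} is
\[
H=H_0+\frac1{2\pi}\int_\T V(|u|^2)\,dx,\qquad H_0=\sum_n n^2I_n .
\]
All Hamiltonians below are invariant under the rotations $\theta_n=\al+n\beta$, that is, they conserve mass and momentum. We write $C$ for constants depending only on $f$ and $s$.

Let $S$ be the matrix with $S_{a\bar a}=1$ and all other entries zero. For sequences $x=(x_n)$, and for matrices $A=(A_{aa'})$ on a cofinite set of modes, put
\[
\|x\|_*=|c|+\sum_n|x_n-c|,\qquad\|A\|_*=|c|+\sum_{a,a'}|A_{aa'}-cS_{aa'}| .
\]
Here $c$ is the unique constant making the sum finite, and the norm is infinite if there is none.

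\begin{lemma}\label{compo}
Let $\BB_0,\BB_1,\dots$ be compact sets of real points of $\ell^1$, all containing a compact set $\CC$. Let $\phi_j:\BB_{j+1}\to\BB_j$ be continuous injections with distortion at most $\delta_j$, and set $\Psi_{i,j}=\phi_i\circ\dots\circ\phi_{j-1}$, $\Psi_{j,j}={\rm id}$. Assume that $\|\Psi_{i,j+1}-\Psi_{i,j}\|_1\le e_j$ on $\CC$ for all $i\le j$, with $\sum e_j<\infty$. Then $\Psi=\lim_j\Psi_{0,j}$ is a continuous injection on $\CC$ with distortion at most $\delta=\sum\delta_j$.
\end{lemma}

\begin{proof}
The uniform limits $\Psi_{i,\infty}:\CC\to\BB_i$ satisfy $\Psi=\Psi_{0,i}\circ\Psi_{i,\infty}$ and tend uniformly to the identity. If $\Psi z=\Psi z'$, then $\Psi_{i,\infty}z=\Psi_{i,\infty}z'$ for all $i$, so $z=z'$. If continuous maps $T_j$ converge to $T$ uniformly on a compact set $A$, then $\limsup\mu(T_jA)\le\mu(TA)$. Apply this to the inequalities $\mu(\Psi_{0,j}A)\ge e^{-\delta}\mu(A)$ and $\mu(\Psi A)\le e^\delta\mu(\Psi_{j,\infty}A)$.
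\end{proof}

\section{A convergent resonant normal form}\label{nf}

For a tuple $\ba=(a_1,\dots,a_d)$ with $a_i=(n_i,\iota_i)$, we call $\sum\iota_i$ its mass and $\sum\iota_in_i$ its momentum. We set $\Omega(\ba)=\sum\iota_in_i^2$ and $z^\ba=z_{a_1}\cdots z_{a_d}$, so that $\{H_0,z^\ba\}=\ii\Omega(\ba)z^\ba$. This section proves the following result.

\begin{prop}\label{normal}
There are $r_0>0$, real Hamiltonians $Z_d$, homogeneous of degrees $d=2q,2q+2,\dots$, and a map $\Theta$ on the real ball $\|z\|_Y\le r_0$, with $\|\Theta z\|_Y\le2\|z\|_Y$, such that
\begin{enumerate}
\item $Z_{2q}$ is the sum of the monomials of $\frac\kappa{2\pi}\int|u|^{2q}$ with $\Omega=0$, and all monomials of $Z_d$ have $|\Omega|<d^{12}$;
\item $|Z_d|+\|\nabla Z_d\|_1+\|\nabla^2Z_d\|_*\le C^d$ for $\|z\|_1\le1$;
\item $\Theta$ maps the solutions of $H_0+\sum Z_d$ which stay in the ball to solutions of \eqref{nls};
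\item on the ball of radius $r\le r_0$, $\Theta$ is a continuous injection with distortion at most $C\e^{-2}r^4$.
\end{enumerate}
\end{prop}

\subsection{A class of polynomials}

Write a Hamiltonian of degree $d$ as $F=\sum F_\ba z^\ba$, with symmetric coefficients. For a $(d-2)$-tuple $\bb$ of mass zero and momentum $k=k(\bb)$, define the sequence
\[
F^\bb(n)=F_{(n,+),(n+k,-),\bb},\qquad n\in\Z .
\]
With $[x]_r=\inf_{c}\|x-c\|_{\ell^r}$, set
\[
N(F)=\max\Big\{\sup_\ba|F_\ba|,\ \ d^{-6}\sup_{k(\bb)\ne0}[F^\bb]_2,\ \ d^{-12}\sup_{k(\bb)=0}[F^\bb]_1\Big\}.
\]
By interpolation, $[F^\bb]_2\le2d^6N(F)$ for every $\bb$.

Let $B=d^{12}$ if $d>2q$, and $B=1$ if $d=2q$. Let $\psi(y)=1/y$ for $|y|\ge B$, and $\psi(y)=0$ otherwise. For $G$ of degree $d\ge2q$, let $\Pi G$ be the sum of its monomials with $|\Omega|<B$, and let
\[
\chi_G=\ii\sum_\ba G_\ba\,\psi(\Omega(\ba))\,z^\ba,\qquad\text{so that}\quad\{H_0,\chi_G\}=\Pi G-G .
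\]

\begin{lemma}\label{toep}
If $G$ and $F$ have degrees $d,e\ge2q$, then $N(\Pi G)\le N(G)$ and
\[
N(\{F,\chi_G\})\le C\,e\,d^{-5}N(F)N(G).
\]
\end{lemma}

\begin{proof}
We start with two elementary facts.

(i) The function $y(n)=\Omega((n,+),(n+k,-),\bb)$ equals $-2kn+{\rm const}$. If $k\ne0$, then $|y|<B$ for at most $B$ values of $n$, $\|\psi\circ y\|_{\ell^2}\le C$, and
\begin{equation}\label{shift}
\sum_n|\psi(y(n))-\psi(y(n-k))|\le6 .
\end{equation}
Indeed, at most one $n$ has $|y(n)|<|k|$. Once the value of $\psi\circ y$ at this point is replaced by zero, the sequence has total variation at most $4/|k|$.

(ii) If two indices of the same sign vary with fixed sum, $\Omega$ is a polynomial $y(n)=\pm2n^2+\dots$. Then $|y|\le T$ for $O(\sqrt T)$ values of $n$, for $T\ge1$, and so $\|\psi\circ y\|_{\ell^1}\le C$.

The bound on $\Pi G$ follows from (i). Now let $N(F)=N(G)=1$ and $\chi=\chi_G$. By (i),
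\[
|\chi_\ba|\le Cd^{-12},\qquad[\chi^\bb]_2\le C\ \text{ for all }\bb,\qquad[\chi^\bb]_1\le C\ \text{ if }k(\bb)=0 .
\]
The coefficient $\{F,\chi\}_\ba$ is $-\ii de$ times the average of $\iota(c)F_{c,\ba'}\chi_{\bar c,\ba''}$ over the splittings of $\ba$ into tuples $\ba'$ and $\ba''$ of lengths $e-1$ and $d-1$. Here the index $c$, with sign $\iota(c)$, is fixed by conservation of mass and momentum. Each term is at most $Cd^{-12}$.

Take $\ba=((n,+),(n+k,-),\bb)$. The degree of the bracket exceeds both $d$ and $e$. Hence it suffices to arrange the terms, singly or in pairs, into sequences $x(n)$ with
\begin{equation}\label{goal}
[x]_2\le C(1+e^6d^{-12})\ \text{ if }k\ne0,\qquad[x]_1\le C(d^6+e^6+e^{12}d^{-12})\ \text{ if }k=0 .
\end{equation}
If the two varying indices belong to the same factor, the other factor does not depend on $n$, and \eqref{goal} is immediate. Otherwise, let $\bb'$ and $\bb''$ be the parts of $\bb$ belonging to $F$ and $\chi$. If their masses are non-zero, $\chi$ carries two varying indices of the same sign, and (ii) applies. If their masses vanish, let $k'$ and $k''$ be their momenta, and add the two terms obtained by exchanging the varying indices. This gives
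\[
x(n)=F^{\bb'}(n+k'')\,\chi^{\bb''}(n)-F^{\bb'}(n)\,\chi^{\bb''}(n+k'),\qquad k=k'+k''.
\]
For $k\ne0$ use $[xx']_2\le[x]_2\sup|x'|+[x']_2\sup|x|$. For $k'=k''=0$ we have $x=0$. For $k'=-k''\ne0$, replace $F^{\bb'}$ and $G^{\bb''}$ by their limits as $|n|\to\infty$. By (i) and the Cauchy--Schwarz inequality, the error has $\ell^1$ norm at most $C(e^6+d^6)$. What remains is bounded by \eqref{shift}.
\end{proof}

\subsection{Construction of the normal form}

\noindent\emph{Proof of Proposition \ref{normal}, items 1 to 3.}
For a series $F=\sum F_d$ put $N_r(F)=\sum N(F_d)r^d$. Fix a small $\bar r$ and set $r_d=\bar r(1+1/d)$. Start from $F^{(2q)}=H-H_0$. Its sequences $F^\bb$ are constant, so $N_{2\bar r}(F^{(2q)})\le C_0\bar r^4$, with $C_0$ depending only on $f$.

Given $F^{(d)}$, let $G$ be its part of degree $d$, let $\chi_d=\chi_G$, and let $\varphi_d$ be the time-one flow of $\chi_d$. Then $(H_0+F^{(d)})\circ\varphi_d=H_0+F^{(d+2)}$, where
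\[
F^{(d+2)}=F^{(d)}-(G-\Pi G)+\sum_{k\ge1}\ad_{\chi_d}^k\Big(\frac{F^{(d)}}{k!}-\frac{G-\Pi G}{(k+1)!}\Big).
\]
The last sum contains only degrees larger than $d$. Assume $N_{r_d}(F^{(d)})\le2C_0\bar r^4$. For $r'<r\le r_d$, Lemma \ref{toep} gives
\[
N_{r'}(\ad_{\chi_d}F)\le C\bar r^2d^{-5}\frac r{r-r'}N_r(F).
\]
We have $r_d/(r_d-r_{d+2})\le d^2$. Dividing $[r_{d+2},r_d]$ into $k$ equal parts, we get
\[
N_{r_{d+2}}(\ad^k_{\chi_d}F)\le k!\,(C\bar r^2d^{-3})^kN_{r_d}(F).
\]
Therefore $N_{r_{d+2}}(F^{(d+2)})\le(1+C\bar r^2d^{-3})N_{r_d}(F^{(d)})$, and the induction closes if $\bar r$ is small. The polynomials $Z_d=\Pi G$ satisfy item 1, and
\begin{equation}\label{coef}
N(Z_d)\le C^d,\qquad|(\chi_d)_\ba|\le C^d/(1+|\Omega(\ba)|).
\end{equation}

In item 2 only the Hessian needs comment. It equals $d(d-1)\sum_\bb A^\bb z^\bb$, with $A^\bb_{aa'}=(Z_d)_{a,a',\bb}$. If $\bb$ has zero mass and momentum, $A^\bb$ is supported on $a'=\bar a$, and $\|A^\bb\|_*\le3d^{12}N(Z_d)$. Otherwise, by item 1 and the facts (i) and (ii), $A^\bb$ has at most $Cd^{12}$ non-zero entries. This proves item 2.

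By \eqref{coef}, $\|X_{\chi_d}(z)\|\le(C\|z\|)^{d-2}\|z\|$, both in $\ell^1$ and in $Y$. So the symplectic maps $\Theta_d=\varphi_{2q}\circ\dots\circ\varphi_{d-2}$ converge uniformly, with their derivatives, on small complex balls of both spaces, and all partial compositions are uniformly Lipschitz. Let $\Theta$ be the limit. On a small ball of $Y$ we have $X_H\circ\Theta_d=D\Theta_d\,X_{H_0+F^{(d)}}$, as an identity in $\ell^1$. Moreover $F^{(d)}\to\sum Z_{d'}$ in $N_{\bar r/2}$. Letting $d\to\infty$ gives item 3.\qed

\subsection{Effect on the Gaussian measure}

\noindent\emph{Proof of Proposition \ref{normal}, item 4.}
Order a tuple of zero momentum so that $|n_1|\ge|n_2|\ge\dots$. Then $\jap{n_2}\ge\jap{n_1}/d$ and $|\iota_1n_1^2+\iota_2n_2^2|\le|\Omega|+dn_3^2$. Hence, directly if $\iota_1=\iota_2$ and by the mean value theorem otherwise,
\[
\Big|\sum_i\iota_i\jap{n_i}^{2s}\Big|\le Cd^2\jap{n_1}^{2s-2}\jap{n_3}^2(1+|\Omega|).
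\]
Let $\chi_d^J$ be obtained from $\chi_d$ by setting to zero the modes $|n|>J$, and let $E_J=\sum_{|n|\le J}\jap n^{2s}I_n$. The index $a_2$ is determined by the others, and $2s-2-2\sigma=-3/2$. So \eqref{coef} gives, for $\|z\|_Y\le3r$ and uniformly in $J$,
\[
|\{E_J,\chi_d^J\}|\le(Cr)^d\sum_{n}\jap{n}^{-3/2}\Big(\sum_n\jap n^{2-\sigma}\Big)^{d-2}\le(C'r)^d .
\]
The time-one flow $\varphi_d^J$ of $\chi_d^J$ preserves the Lebesgue measure in the modes $|n|\le J$ and fixes the other modes. Thus it has distortion at most $\delta_d=\e^{-2}(C'r)^d$ on the ball of radius $2r$. On that ball $\varphi_d^J\to\varphi_d$ uniformly in $\ell^1$, by Gronwall's inequality. As in Lemma \ref{compo}, $\mu(\varphi_dA)\ge e^{-\delta_d}\mu(A)$ for compact $A$, and the inverse flow gives the opposite bound. Now apply Lemma \ref{compo} to the real $Y$-balls of radii $r\exp\sum_{d'\ge d}(Cr)^{d'-2}\le2r$.\qed

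\section{Domains, norms and uniform bounds}\label{norms}

\subsection{Scales and cells}

For small $\eta>0$ set
\[
\HH=\lambda H_0+\sum_d\eta^{d-2q}Z_d,\qquad\lambda=\eta^{2-2q}.
\]
If $z(t)$ solves the equations of $\HH$, then $\eta z(t/\lambda)$ solves those of $H_0+\sum Z_d$. In the variable $z$ the Gaussian measure is $\hat\mu=\mu_{s,\e/\eta}$, and distortion refers to $\hat\mu$ until we undo the scaling. Under $\hat\mu$ all actions and angles are independent, the angles are uniform, and $I_n$ is exponential with rate $\beta_n=(\eta/\e)^2\jap n^{2s}$.

Given a small $\g_0$, set $\g_{j+1}=\g_j^{1.01}$ and $\tau_j=2+1/(j+1)$. We work at a fixed generation $j$, omit this index, and mark generation $j+1$ by a $+$. Put
\[
\rho=\g^{1.2},\quad L=\g^{-2/\sigma},\quad M=L^3,\quad K=\log^2\g,\quad\Delta=\tfrac14(\tau_j-\tau_{j+1}),\quad p=\tfrac1{50}.
\]
We treat two cases at once.
\begin{itemize}
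\item \emph{Case A} (any $q$ and $\e$). Set $b_0=2$ and $Q^0_0=[1,1+\g_0]$, and take $\eta\le\e$.
\item \emph{Case B} ($q=2$, $\e$ small). Set $b_0=\g_0^3$ and $Q_0^0=[0,b_0]$, and take $\eta^2=\e^2M_0\g_0^{-3}$.
\end{itemize}
For $n\neq0$ set $b_n=\g_0^3\jap n^{-2\sigma}$ and $Q_n^0=[0,b_n]$. In both cases
\begin{equation}\label{rate}
\beta_nb_n\le M_0\jap n^{1/2}.
\end{equation}

\begin{rmk}\label{conv}
The constants are chosen in the order $s_0,\g_0,\eta$. We write $\Lambda$ for any quantity bounded by $M^c$ with $c$ an absolute constant. Only finitely many $c$ occur, so we can fix $s_0$ in such a way that always
\[
\Lambda\le\g^{-0.0001}.
\]
Then $\g_0$ is taken small in terms of $f,s,\delta$. In particular $C$, $K^{2\sigma}$ and $1/\Delta$ are at most $M$, and $e^{-\Delta K}\le\g$, for every $j$. Finally $\eta$ is taken small in terms of all the above. In Case B this is the condition $\e\le\e_0$.
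\end{rmk}

A mode $n$ is \emph{active} if $b_n>\g$. A \emph{cell} of generation $j$ is a product $Q=\prod Q_n$ of closed intervals $Q_n\subset[0,b_n]$, with $\g/4\le|Q_n|\le\g$ if $n$ is active and $Q_n=[0,b_n]$ otherwise. Thus $Q^0$ is a cell of generation $0$. Define radii $R_n$, non-increasing in $j$, by
\[
R_n^2=\max\{b_n,\ b_n^{0.1}\g^{0.9},\ \rho\}.
\]
Inactive modes have $R_n^2\le\g$, and $R_n^2=\rho$ if $b_n\le\g^3$. For $|n|>L$ we have $b_n\le\g^4$, so that $R_n^2=\rho$ and $R_{n,+}^2=\rho_+$.

Let $w=(z_a)_{|n|>M}$. For a cell $Q$ and $2\le\tau\le4$, let $D(\tau)$ be the open subset of the complex space $\ell^1$ given by
\[
|z_n^\pm|<\tau R_n\ \ (|n|\le M),\qquad\dist(I_n,Q_n)<\tau\g\ \ (n\text{ active}),\qquad\|w\|_1<\tau\sqrt\rho .
\]
All these domains are rotation invariant and lie in the ball $\|z\|_1\le20$. For $F$ holomorphic on $D(\tau)$ define the submultiplicative norm
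\[
|F|_\tau=\sup_{D(\tau)}\Big(|F|+\sqrt\rho\,\|\nabla_wF\|_1+\frac\rho2\|\nabla_w^2F\|_*\Big).
\]
If it is finite, $\nabla_wF$ and $\nabla_w^2F$ are holomorphic with values in the corresponding Banach spaces, being bounded and componentwise holomorphic.

Expand $F$ in Fourier series with respect to the rotations of the modes $|n|\le M$ and the rotations $\theta_n=n^2t$. This gives \emph{harmonics} $F_{\nu,\Omega}$, indexed by $\nu\in\Z^{\{|n|\le M\}}$ and $\Omega\in\Z$. With $|\nu|=\sum|\nu_n|$, set
\[
\|F\|_\tau^p=\sum_{\nu,\Omega}\Big(e^{\tau(|\nu|+|\Omega|^{1/12})}|F_{\nu,\Omega}|_\tau\Big)^p .
\]
Then $\|\cdot\|_\tau^p$ is subadditive and $\sum|F_{\nu,\Omega}|_\tau\le\|F\|_\tau$. We denote by $F^\circ$ the average of $F$ over the rotations of the modes $|n|>M$. Averages do not increase these norms.

\subsection{Cauchy estimates}

\begin{lemma}\label{cauchy}
The following hold with an absolute constant $c$.
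\begin{enumerate}
\item If $U$ is holomorphic on $D(\tau+\al)$ with values in a Banach space, then on $D(\tau)$
\[
\|dU[X_G]\|\le cM(\rho\al\al')^{-1}\sup\|U\|\;|G|_{\tau+\al'} .
\]
\item $\|\{F,G\}\|_\tau\le cM(\rho\al\al')^{-1}\|F\|_{\tau+\al}\|G\|_{\tau+\al'}$.
\item If $\vartheta=cM\rho^{-1}\al^{-2}\|\chi\|_{\tau+2\al}\le1/2$, then the flow of $\chi$ maps $D(\tau)$ into $D(\tau+\al)$ for complex times $|t|\le2$, and $\|\ad_\chi^kF\|_\tau\le k!\,\vartheta^k\|F\|_{\tau+\al}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z\in D(\tau)$ and $|n|\le M$. Let $m=\max\{|z_n^+|,|z_n^-|,\sqrt\rho\}$ and $\mathcal L=z_n^+\partial_n^+-z_n^-\partial_n^-$. We stay in $D(\tau+\al)$ if we move one of $z_n^\pm$ by $\al\rho/m$, or if we rotate the mode by a complex angle of modulus $\al/8$. Hence
\begin{equation}\label{two}
\|\partial_n^\pm U\|\le\frac m{\rho\al}\sup\|U\|,\qquad\|\mathcal LU\|\le\frac8\al\sup\|U\| .
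\end{equation}
It follows that $\|\{U,G\}_n\|\le16(\rho\al\al')^{-1}\sup\|U\|\sup|G|$. This is immediate if $m=\sqrt\rho$. If, say, $m=|z_n^+|$, use
\[
\{U,G\}_n=-\ii\,(\mathcal LU\,\partial_n^-G-\partial_n^-U\,\mathcal LG)/z_n^+ .
\]
The $w$-component of $X_G$ has $\ell^1$ norm at most $|G|_\tau/\sqrt\rho$, and $w$ can be moved by $\al\sqrt\rho$. This proves item 1.

For item 2 it is enough to prove the inequality for the norms $|\cdot|$, since the indices of harmonics add under brackets and the weights are submultiplicative. Differentiate $\{F,G\}$ at most twice in $w$. If all derivatives fall on one factor, item 1 applies. There remains the matrix
\[
\{\partial_aF,\partial_{a'}G\}+\{\partial_{a'}F,\partial_aG\}.
\]
The contribution of a mode $|n|\le M$ is estimated by the same formulas, with tensor products of $\ell^1$-valued functions. The modes $|n|>M$ contribute $AJA'-A'JA$, where $A=\nabla_w^2F$, $A'=\nabla_w^2G$ and $J_{aa'}=\{z_a,z_{a'}\}$. The terms containing $S$ twice cancel, so this matrix has norm at most $2\|A\|_*\|A'\|_*$.

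For item 3, on $D(\tau+\al)$ the estimates \eqref{two} give
\[
|\dot z_n^\pm|\le\frac{4R_n\|\chi\|_{\tau+2\al}}{\rho\al},\qquad|\dot I_n|\le\frac{8\|\chi\|_{\tau+2\al}}\al\quad(|n|\le M),\qquad\|\dot w\|_1\le\frac{\|\chi\|_{\tau+2\al}}{\sqrt\rho}.
\]
These confine the flow. Finally apply item 2 $k$ times, with loss $\al/k$ on the first argument and $\al$ on $\chi$, and enlarge $c$.
\end{proof}

A rotation invariant holomorphic function $g$ on $D(\tau)$ is also invariant under complex rotations. So it depends only on the actions, and it is holomorphic in each of them. We write $\nabla_Ig=(\partial_{I_m}g)_{m\in\Z}$.

\begin{lemma}\label{actions}
If $g$ is rotation invariant, then on $D(\tau)$, for all $n\in\Z$,
\[
\|\nabla_Ig\|_*\le\frac{cM}{\rho\al}|g|_{\tau+2\al},\qquad\|\partial_{I_n}\nabla_Ig\|_*\le\frac{cM}{\rho^2\al^3}|g|_{\tau+2\al}.
\]
\end{lemma}

\begin{proof}
We prove the first bound on $D(\tau+\al)$. We may assume $|z_m^+|=|z_m^-|$ for all $m$, since such a point with the same actions lies in the same domain. For $|m|\le M$ the action $I_m$ can be moved by $\al\rho$, and Cauchy's estimate applies. For $|m|>M$ we have $\partial_m^+\partial_m^-g=\partial_{I_m}g+I_m\partial_{I_m}^2g$ and $(\partial_m^+)^2g=(z_m^-)^2\partial_{I_m}^2g$. Thus
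\[
|\partial_{I_m}g-\partial_m^+\partial_m^-g|=|(\partial_m^+)^2g|,
\]
and the bound follows from the one on $\|\nabla_w^2g\|_*$. For the second bound, any single action of such a point of $D(\tau)$ can be moved by $\al^2\rho/4$ within $D(\tau+\al)$.
\end{proof}

\subsection{Restriction to a smaller cell}

Call two indices $a$ and $\bar a$ a \emph{pair}.

\begin{lemma}\label{arith}
If a tuple of at most three indices contains no pair and has momentum $k$, then each of its modes satisfies $|n_i|\le2k^2+|\Omega|$.
\end{lemma}

\begin{proof}
If all signs agree, then $n_i^2\le|\Omega|$. For two indices of opposite signs, $|n_1-n_2|=|k|\ne0$ and $|n_1+n_2|=|\Omega/k|$. In the remaining case we may take the signs $(+,+,-)$. Then $k^2-\Omega=2(n_1-n_3)(n_2-n_3)$, and both factors are non-zero. So each is at most $|k^2-\Omega|/2$ in modulus, and we conclude from $k=n_1+n_2-n_3$.
\end{proof}

Let $Q_+\subset Q$ be a cell of generation $j+1$, with domains $D_+(\tau)$ and norms $|\cdot|^+_\tau$, $\|\cdot\|_\tau^+$. Set
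\[
\mathcal A=\{n:\ b_n>\g^{1.009}\}.
\]

\begin{lemma}\label{restrict}
One has $D_+(\tau)\subset D(\tau)$. If $G$ is a single harmonic with index $(\nu,\Omega)$, then
\begin{enumerate}
\item $\|G\|^+_\tau\le C\|G\|_\tau$;
\item $\|G\|_\tau^+\le C\g^{0.0243}\|G\|_\tau$, if $\sum_{n\notin\mathcal A}|\nu_n|\ge6$;
\item $\|G-G^\circ\|_\tau^+\le\Lambda\g^{0.024}\|G\|_\tau$, if $|\nu|+|\Omega|^{1/12}\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde D$ be obtained from $D_+(\tau)$ by multiplying by $M_+^{51}$ the radii of the modes $M<|n|\le M_+$. Let $|\cdot|_\sim$ be the norm $|\cdot|^+_\tau$ with the supremum taken over $\tilde D$. On $\tilde D$,
\begin{equation}\label{room}
\sum_{|n|>M}|z_a|<5M_+^{52}\tau\sqrt{\rho_+}=\tau\sqrt\rho/\zeta_0,\qquad\zeta_0:=\g^{-0.006}/(5M_+^{52})\ge8 .
\end{equation}
Hence $\tilde D\subset D(\tau)$ and $|G|_\sim\le|G|_\tau$. Expand $G=\sum G_{\nu'}$ with respect to the rotations of the modes $M<|n|\le M_+$. Rotating them by imaginary angles gives $|G_{\nu'}|_\tau^+\le M_+^{-51|\nu'|}|G|_\sim$. Moreover
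\[
\sum_{\nu'}(e^4M_+^{-51})^{p|\nu'|}\le(1+CM_+^{-1.02})^{2M_+}\le C .
\]
So $\|G\|^+_\tau\le Ce^{\tau(|\nu|+|\Omega|^{1/12})}|G|_\sim$. This proves item 1 and reduces the other items to estimates in $|\cdot|_\sim$.

For $n\notin\mathcal A$ the definition of the radii gives $R_{n,+}^2\le\g^{0.0081}R_n^2$. For such $n$ with $|n|\le M$, we can therefore multiply one of $z_n^\pm$ by $\g^{-0.00405}$ and divide the other by the same number, without leaving $D(\tau)$. This gains a factor $\g^{0.00405|\nu_n|}$ for each such mode, and item 2 follows.

For item 3, expand $G-G^\circ$ in Taylor series in the modes $|n|>L$. The tuple of such modes in any monomial has momentum at most $KL$, and its value of $\Omega$ is at most $K^{12}+KL^2$, in modulus. After all pairs are removed, it still contains a mode $|n|>M$. Since $3K^2L^2+K^{12}\le M$, Lemma \ref{arith} shows that it has at least four indices. Now dilate the modes $|n|>L$ by $\zeta\in\mathbb C$, $|\zeta|\le\zeta_0$. By \eqref{room} this maps $\tilde D$ into $D(\tau)$, and the dilated function has $|\cdot|_\sim$ norm at most $2|G|_\tau$. It vanishes to order four at $\zeta=0$. The Schwarz lemma gives $|G-G^\circ|_\sim\le2\zeta_0^{-4}|G|_\tau$.
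\end{proof}

\section{The iteration: proof of Theorem \ref{conj}, part 1}\label{step}

\subsection{The twist and the first generation}

One has $\jap{Z_{2q}}=\kappa\sum_{|\al|=q}(q!/\al!)^2I^\al$. Let $T^0$ be its Hessian in the actions at the point $\mathbf e$ where $I_0=1$ and all other actions vanish. For a finitely supported $\nu$, with $m=\sum\nu_n$, a direct computation gives
\begin{align*}
(T^0\nu)_0&=\kappa q(q-1)\,[\,qm-(q-1)\nu_0\,],\\
(T^0\nu)_n&=\kappa q^2(q-1)\,[\,(q-1)m-(q-2)\nu_0-\tfrac12(q-1)\nu_n\,],\qquad n\ne0 .
\end{align*}
The forms $qm-(q-1)\nu_0$ and $(q-1)m-(q-2)\nu_0$ are independent. So there is $c_0>0$, depending only on $f$, such that
\begin{align}
\|T^0\nu\|_\infty&\ge c_0\max\{\|\nu\|_\infty,|m|\},\label{tw1}\\
\max_{n\in\mathcal A}|(T^0\nu)_n|&\ge c_0\max_{n\in\mathcal A}|\nu_n|\qquad\text{if }m=0 .\label{tw2}
\end{align}
In \eqref{tw2} we used that $0\in\mathcal A$ in Case A, and that $q=2$ in Case B.

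We say that a real Hamiltonian $h+P$, with $h=\lambda H_0+g$, is \emph{normalized on a cell $Q$} of generation $j$ if $g$ and $P$ are holomorphic on $D(\tau_j)$, $g$ is rotation invariant, and
\begin{equation}\label{h1}
\jap P=0,\qquad\|P\|_{\tau_j}\le\g^{2.35},
\end{equation}
and if on $D(\tau_j)$, for all $n$, the rows $T_n=\partial_{I_n}\nabla_Ig$ of the Hessian $T$ satisfy
\begin{equation}\label{h2}
\|T_n-T_n^0\|_*\le\frac{c_0}{20}+\sum_{i<j}\g_i^{0.05},\qquad|\partial_{I_n}g|\le C_1+\sum_{i<j}\g_i .
\end{equation}
Here $C_1-1$ is a bound for all the $|\partial_{I_n}\jap{Z_{2q}}|$ on $\|z\|_1\le20$. The right-hand sides in \eqref{h2} are less than $c_0/10$ and $C_1+1$. We write $\om_n=\lambda n^2+\partial_{I_n}g$.

\begin{lemma}\label{init}
The Hamiltonian $\HH$ is normalized on $Q^0$, with $g=\sum\eta^{d-2q}\jap{Z_d}$.
\end{lemma}

\begin{proof}
By Proposition \ref{normal}, $Z_d$ has at most $(2d+1)^{2M+1}\cdot2d^{12}$ harmonics, each with weight and norm at most $C^d$. So the terms with $d>2q$ have total norm $\|\cdot\|_4$ tending to zero as $\eta\to0$, for fixed $\g_0$. By Lemma \ref{actions} they are negligible in \eqref{h2} as well.

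The function $\jap{Z_{2q}}$ is a polynomial in the power sums $\sum_nI_n^k$. Hence the rows of its Hessian are Lipschitz from bounded sets of $\ell^1$ to the norm $\|\cdot\|_*$, uniformly in the row. In Case A we have $\|I-\mathbf e\|_1\le\Lambda\g$ on $D(4)$, and in Case B the Hessian is constant. This proves \eqref{h2}.

By Lemma \ref{arith}, each monomial of $W=Z_{2q}-\jap{Z_{2q}}$ has degree at least four in the modes $n\ne0$. These modes have $R_n^2=\rho$, so their total $\ell^1$ norm on $D(4)$ is at most $20M\sqrt\rho$. Let $W_r$ be the part of degree $r$ in them. Dilating these modes and using item 2 of Proposition \ref{normal}, we find $|W_r|_4\le C(20M\sqrt\rho)^r$. Since $W_r$ has at most $(CM)^r$ harmonics,
\[
\|W\|_4\le C\sum_{r=4}^{2q}\big((CM)^{51}\sqrt\rho\big)^r\le\Lambda\g^{2.4},
\]
which gives \eqref{h1}.
\end{proof}

\subsection{The iterative step}

Let $h+P$ be normalized on $Q$, and write $\tau=\tau_j$. The average $(P_{\nu,\Omega})^\circ$ vanishes unless $\nu\ne0$, $\sum\nu_n=\sum n\nu_n=0$ and $\Omega=\Omega(\nu):=\sum n^2\nu_n$. Call it $P_\nu$ in that case. Let $\mathcal N$ be the set of such $\nu$ for which
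\[
|\nu|+|\Omega(\nu)|^{1/12}\le K,\qquad\sum_{n\notin\mathcal A}|\nu_n|\le5 .
\]
Given a cell $Q_+\subset Q$ of generation $j+1$, call $\nu\in\mathcal N$ \emph{resonant} if $|\nu\cdot\om(\xi)|\le\g^{1.0098}$ for all $\xi\in Q_+$. Call $Q_+$ \emph{good} if
\begin{equation}\label{good}
\sum_{\nu\ \rm resonant}\|P_\nu\|_\tau^p\le\g^{0.0005}\|P\|_\tau^p .
\end{equation}
The norms in \eqref{good} are those of $Q$, so they do not depend on $Q_+$. On a good cell define
\[
P^{\rm nr}=\sum P_\nu,\qquad\chi=\sum\chi_\nu,\qquad\chi_\nu=\frac{\ii P_\nu}{\nu\cdot\om(I)},
\]
with the sums over the non-resonant $\nu\in\mathcal N$. Then $\chi$ is real and $\{h,\chi\}=-P^{\rm nr}$. Let $\phi$ be the time-one flow of $\chi$.

\begin{rmk}\label{finite}
The function $\chi$ is invariant under the rotations of the modes $|n|>M$. So $\phi$ preserves the actions of these modes and commutes with their rotations. In particular the unboundedness of $H_0$ plays no role in the composition with $\phi$.
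\end{rmk}

\begin{prop}\label{kam}
Let $Q_+$ be good. Then $\|\chi\|_\tau^+\le\g^{1.34}$, the map $\phi$ sends $D_+(\tau_{j+1})$ into $D(\tau)$, and $(h+P)\circ\phi$ is normalized on $Q_+$. On $D_+(\tau_{j+1})$ one has
\begin{equation}\label{incr}
|\om_n^+-\om_n|\le\g^{1.26},\qquad\|U\circ\phi-U\|\le\g^{0.12}\sup\|U\|,
\end{equation}
for all $n$ and all bounded Banach-valued holomorphic $U$ on $D(\tau)$.
\end{prop}

\begin{proof}
\emph{The divisors.} We claim that $|\om_n-\om_n(\xi)|_\tau^+\le\Lambda\g_+$ for all $\xi\in Q_+$. On $D_+(\tau)$ we have $\|I-\xi\|_1\le\Lambda\g_+$, and $|T_{nm}|\le C$ by \eqref{h2}. Changing one action at a time bounds the supremum. For $a=(m,\iota)$ and $a'=(m',\iota')$ with $|m|,|m'|>M_+$,
\[
\partial_a\om_n=z_{\bar a}T_{nm},\qquad\partial_a\partial_{a'}\om_n=S_{aa'}T_{nm}+z_{\bar a}z_{\bar a'}\,\partial_{I_{m'}}T_{nm}.
\]
By \eqref{room}, $I_{m'}$ can be moved by $\rho/4$ within $D(\tau)$, so $|\partial_{I_{m'}}T_{nm}|\le C/\rho$. Together with $\|T_n\|_*\le C$, this proves the claim.

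For non-resonant $\nu$, choose $\xi\in Q_+$ with $|\nu\cdot\om(\xi)|>\g^{1.0098}$. By the claim, $|\nu\cdot\om-\nu\cdot\om(\xi)|^+_\tau\le\g^{1.0099}$. A Neumann series gives $|1/(\nu\cdot\om)|^+_\tau\le2\g^{-1.0098}$. Hence $\|\chi\|_\tau^+\le C\g^{1.3402}\le\g^{1.34}$.

\emph{The quadratic terms.} Since $\rho_+=\g^{1.212}$, Lemma \ref{cauchy} applies on $D_+$ with $\al=\Delta$ and $\vartheta\le\Lambda\g^{0.128}$. It gives the statement on the range of $\phi$ and the second bound in \eqref{incr}. It also gives
\[
(h+P)\circ\phi=h+(P-P^{\rm nr})+P',\qquad P'=\sum_{k\ge1}\ad_\chi^k\Big(\frac P{k!}-\frac{P^{\rm nr}}{(k+1)!}\Big),
\]
with $\|P'\|^+_{\tau-2\Delta}\le\Lambda\g^{2.478}$. Set $g_+=g+\jap{P'}$ and $P_+=P-P^{\rm nr}+P'-\jap{P'}$. By Lemma \ref{actions}, on $D_+(\tau_{j+1})$ the frequencies change by at most $\Lambda\g^{1.266}$, and the rows $T_n$ by at most $\Lambda\g^{0.054}$. This proves \eqref{h2} at generation $j+1$ and the first bound in \eqref{incr}.

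\emph{The postponed terms.} We split $P-P^{\rm nr}$ into four parts and estimate them in $\|\cdot\|^+_{\tau_{j+1}}$ by Lemma \ref{restrict}.
\begin{itemize}
\item The harmonics with $|\nu|+|\Omega|^{1/12}>K$ give at most $Ce^{-\Delta K}\|P\|_\tau\le C\g\|P\|_\tau$.
\item The differences $P_{\nu,\Omega}-(P_{\nu,\Omega})^\circ$ of the other harmonics give at most $\Lambda\g^{0.024}\|P\|_\tau$.
\item Their averages $P_\nu$ with $\nu\notin\mathcal N$ give at most $C\g^{0.0243}\|P\|_\tau$.
\item The resonant $P_\nu$ give at most $C\g^{0.0005/p}\|P\|_\tau=C\g^{0.025}\|P\|_\tau$, by \eqref{good}.
\end{itemize}
Therefore $\|P_+\|^+_{\tau_{j+1}}\le\Lambda\g^{2.374}\le\g^{2.3735}=\g_+^{2.35}$. Clearly $\jap{P_+}=0$.
\end{proof}

\subsection{Distortion of a step}

For a cell $Q$ of generation $j$, let $B(Q)$ be the compact set of real points such that, for all $n$,
\[
I_n\le\Big(1+\sum_{i\ge j}\g_i^{0.12}\Big)b_n,\qquad\dist(I_n,Q_n)\le2\g^{1.3}.
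\]
It is contained in $D(2)$, because $I_n\le2b_n$ and $\sum_{|n|>M}\sqrt{b_n}\le\Lambda\g^6$.

\begin{lemma}\label{dist}
If $Q_+$ is good, $\phi$ maps $B(Q_+)$ injectively into $B(Q)$, changes each action by at most $\g^{1.3}$, and has distortion at most $\g^{0.1}$.
\end{lemma}

\begin{proof}
Along the flow $\dot I_n=\ii\sum_\nu\nu_n\chi_\nu$, so $|\dot I_n|\le K\g^{1.34}\le\g^{1.3}$.

We also need a bound relative to $b_n$. If $\nu\in\mathcal N$ and $\nu_n\ne0$, there is a mode $m\notin\{0,n\}$ with $\nu_m\ne0$ and $|m|\ge|n|/K$. This follows from conservation of momentum if $n\ne0$, and of mass if $n=0$. In particular $b_m\le K^{2\sigma}b_n$. At a real point of $D_+(\tau)$, rotate the modes $n$ and $m$ by imaginary angles up to the boundary of the domain. Their radii are at least $\sqrt{\rho_+}$, so
\[
|\chi_\nu(z)|\le|\chi_\nu|^+_\tau\,\sqrt{I_nI_m}/\rho_+ .
\]
Hence, as long as $I_k\le4b_k$ for all $k$,
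\begin{equation}\label{rel}
|\dot I_n|\le4K^{\sigma+1}\g^{0.128}\,b_n\le\g^{0.12}b_n .
\end{equation}
Only finitely many actions move, so by continuity \eqref{rel} holds up to time one on the orbits starting in $B(Q_+)$. This proves the inclusion.

Let $z'$ denote the modes $|n|\le M$, and let $(I'',\theta'')$ be the actions and angles of the others. By Remark \ref{finite},
\[
\phi(z',I'',\theta'')=\big(\phi_{I''}(z'),\ I'',\ \theta''+\vartheta''(z',I'')\big),
\]
where $\phi_{I''}$ is a finite-dimensional Hamiltonian flow. The shift of $\theta''$ preserves the Haar measure, and $\phi_{I''}$ preserves the Lebesgue measure. By \eqref{rate} and \eqref{rel}, the logarithm of the Gaussian density of $z'$ changes by at most $\g^{0.12}\sum_{|n|\le M}\beta_nb_n\le\g^{0.1}$. We conclude by Fubini's theorem.
\end{proof}

\section{Measure estimates: proof of Theorem \ref{conj}, part 2}\label{measure}

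\subsection{Measure of the set of good cells}

Let $\mathbb P$ be the law of the actions under $\hat\mu$, and let $h+P$ be normalized on $Q$. For each $n$ which is active at generation $j+1$, cut $Q_n$ into equal intervals of length in $(\g_+/2,\g_+]$, and shorten each of them by $\g_+^{1.1}$ at its right end. The resulting products are the \emph{children} of $Q$. They are finitely many cells of generation $j+1$, and any two of them are at distance at least $\g_+^{1.1}=\g^{1.111}$ in some coordinate.

\begin{lemma}\label{prob}
Conditionally on $Q$, the union of the good children has probability at least $1-\g^{0.0001}$.
\end{lemma}

\begin{proof}
Conditionally on $Q$ the actions are independent, and the density of $I_n$ is decreasing and at most $\beta_n+1/|Q_n|$. In particular the part of $Q$ outside the children has probability at most $\Lambda\g_+^{0.1}$.

We claim that for each $\nu\in\mathcal N$
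\begin{equation}\label{one}
\mathbb P\big(|\nu\cdot\om|\le\g^{1.0098}\ \big|\ Q\big)\le\Lambda\g^{0.0008}.
\end{equation}
Suppose first that $\nu$ vanishes on $\mathcal A$. Then $|\nu|\le5$, and conservation of mass and momentum forces $|\nu|=4$. So $\nu$ comes from a tuple with signs $(+,+,-,-)$, without pairs, and with $n_1+n_2=n_3+n_4$. Then $|\Omega(\nu)|=2|n_1-n_3||n_1-n_4|\ge2$. Thus $|\nu\cdot\om|\ge2\lambda-4(C_1+1)\ge1$ for small $\eta$, and the event is empty.

Otherwise $\|\nu\|_\infty\le5\max_{\mathcal A}|\nu_n|$. Take $n\in\mathcal A$ realizing the maximum on the left of \eqref{tw2}. Since $\sum\nu_m=0$, the constant part of the row $T_n-T_n^0$ does not contribute to $(T\nu)_n$. So on all of $Q$
\[
|\partial_{I_n}(\nu\cdot\om)|=|(T\nu)_n|\ge|(T^0\nu)_n|-\frac{c_0}{10}\|\nu\|_\infty\ge\frac{c_0}2 .
\]
As $n\in\mathcal A$, the density of $I_n$ is at most $\Lambda\g^{-1.009}$, by \eqref{rate}. Integrating first in $I_n$ gives \eqref{one}.

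By \eqref{one}, the left-hand side of \eqref{good}, evaluated on the child containing the random point, has conditional expectation at most $\Lambda\g^{0.0008}\|P\|_\tau^p$. By Markov's inequality, the children which are not good have probability at most $\Lambda\g^{0.0003}$.
\end{proof}

Starting from $Q^0$ and Lemma \ref{init}, we keep at each generation the good children of the cells already kept, and we apply Proposition \ref{kam} to each of them. Let $\mathcal Q$ be the set of actions which lie in a kept cell of every generation. Let $\hat\CC$ be the compact set of real points with actions in $\mathcal Q$. Then
\begin{equation}\label{size}
\hat\mu(\hat\CC)\ge\mathbb P(Q^0)\prod_{j\ge0}(1-\g_j^{0.0001}).
\end{equation}
For $n\ne0$ we have $\mathbb P(I_n>b_n)=e^{-\beta_nb_n}$, and $\beta_nb_n$ is a positive multiple of $\jap n^{1/2}$. Hence $\mathbb P(Q^0)>0$. In Case B we have $\mathbb P(Q^0)\ge1-\sum_ne^{-M_0\jap n^{1/2}}$, so the right-hand side of \eqref{size} exceeds $1-\delta$ for small $\g_0$.

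\subsection{The limit conjugacy}

\noindent\emph{Proof of Theorem \ref{conj}, items 1 and 2.}
Let $\BB_j$ be the union of the sets $B(Q)$ over the kept cells of generation $j$. This union is disjoint, because $4\g_j^{1.3}<\g_j^{1.1}$. The maps $\phi$ of the various cells define a continuous map $\phi_j:\BB_{j+1}\to\BB_j$. By Lemma \ref{dist}, the actions on $\phi_j(B(Q_+))$ are within $2\g_j^{1.3}$ of $Q_+$, whereas distinct children are $\g_j^{1.111}$ apart. So $\phi_j$ is injective, with distortion at most $\g_j^{0.1}$.

On each cell of generation $j$, the map $\Psi_{i,j}=\phi_i\circ\dots\circ\phi_{j-1}$ is holomorphic on $D(\tau_j)$ and bounded by $20$. By \eqref{incr}, Lemma \ref{compo} applies with $e_j=20\g_j^{0.12}$. We obtain a continuous injection $\Psi:\hat\CC\to\BB_0$ with distortion at most $\sum\g_j^{0.1}\le\delta/2$. Again by \eqref{incr}, the frequencies $\om^j$ of generation $j$ converge on $\mathcal Q$ to a continuous limit $\om^\infty$, with
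\begin{equation}\label{omlim}
|\om_n^\infty-\om_n^j|\le2\g_j^{1.26}.
\end{equation}

Fix $z\in\hat\CC$. The curve $y_j(t)=e^{-\ii\om^jt}z$ solves the equations of $h_j$, and $\HH\circ\Psi_{0,j}=h_j+P_j$. Since $\Psi_{0,j}$ is symplectic, $v_j=\Psi_{0,j}(y_j)$ satisfies
\[
\dot v_j=X_\HH(v_j)-d\Psi_{0,j}[X_{P_j}](y_j).
\]
By item 1 of Lemma \ref{cauchy}, the last term has $\ell^1$ norm at most $\Lambda\g_j^{1.15}$. Moreover $v_j(t)\to\Psi(e^{-\ii\om^\infty t}z)$ in $\ell^1$, locally uniformly in $t$. Passing to the limit in each component of the integral equation, we see that this curve solves the equations of $\HH$.

Now undo the scaling by setting
\[
\CC=\eta\,\hat\CC,\qquad\Xi(\eta z)=\Theta(\eta\Psi(z)),\qquad\om(\eta z)=\om^\infty(I(z))/\lambda .
\]
The set $\eta\BB_0$ lies in the $Y$-ball of radius $2\eta$. So item 1 and the bound on the range of $\Xi$ follow from Proposition \ref{normal}, for small $\eta$. On that ball $\Theta$ has distortion at most $C\e^{-2}\eta^4$. This is less than $\delta/2$ for small $\eta$ in Case A. It is so for small $\e$ in Case B, where $\eta/\e$ is fixed. This proves item 2, and \eqref{size} gives the statements on $\mu(\CC)$.\qed

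\subsection{Distribution of the frequencies}

\noindent\emph{Proof of Theorem \ref{conj}, item 3.}
Fix $\nu\ne0$ and choose $n$ with $|(T^0\nu)_n|=\|T^0\nu\|_\infty$. By \eqref{tw1} and \eqref{h2}, $|\partial_{I_n}(\nu\cdot\om^j)|\ge c_0/2$ on every kept cell of every generation. Choose $j_0$ so that $4|\nu|\g_j^{1.26}\le\frac14c_0\g_j^{1.111}$ for all $j\ge j_0$.

Let $\xi\neq\xi'$ be points of $\mathcal Q$ which lie in the same cell of generation $j_0$ and differ only in the coordinate $n$. Let $j\ge j_0$ be the last generation at which they share a cell. Then $|\xi_n-\xi_n'|\ge\g_j^{1.111}$, and \eqref{omlim} gives
\[
|\nu\cdot\om^\infty(\xi)-\nu\cdot\om^\infty(\xi')|\ge\frac{c_0}2|\xi_n-\xi_n'|-4|\nu|\g_j^{1.26}\ge\frac{c_0}4|\xi_n-\xi_n'| .
\]
So the preimage under $\nu\cdot\om^\infty$ of a null subset of $\R$ meets every line in the direction $n$ in a null set. By Fubini's theorem it has probability zero.\qed

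\section{Statistical properties of the flow}\label{stat}

\noindent\emph{Proof of Theorem \ref{main}.}
Set $\KK=\Xi(\CC)$ and $U_tz=e^{-\ii\om(z)t}z$. Solutions of \eqref{nls} in $H^{s-1}$ are unique, so $\Phi_t\circ\Xi=\Xi\circ U_t$. This proves item 1. The map $U_t$ fixes the actions and translates the angles, so it preserves $\mu|_\CC$. Hence the image of $\mu|_\CC$ under $\Xi$ is invariant under $\Phi_t$. Since $\Xi$ has distortion at most $\delta$, this image has a density $\varrho\in[e^{-\delta},e^\delta]$ with respect to $\mu|_\KK$. Items 2 and 3 follow. Finally, $\mu(\KK)\ge e^{-\delta}\mu(\CC)$.\qed

\medskip
\noindent\emph{Proof of Theorem \ref{equi}.}
By item 2 of Theorem \ref{conj}, $m$ is the image under $\Xi$ of $F\mu|_\CC$ for some $F\in L^1(\mu|_\CC)$. Let $m_\infty$ be the image of $\jap F\mu|_\CC$. It is invariant, and $m_\infty\ll\mu$. With $G=\mathbf 1_A\circ\Xi$, we must show that
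\[
\int_\CC F\,(G\circ U_t)\,d\mu\longrightarrow\int_\CC\jap F\,G\,d\mu\qquad\text{as }t\to\pm\infty .
\]
Since $G$ is bounded, we may assume $F\in L^2$. Since $U_t$ acts unitarily on $L^2(\mu|_\CC)$, it is then enough to take $F=F_1(I)e^{-\ii\nu'\cdot\theta}$ and $G=G_1(I)e^{\ii\nu\cdot\theta}$, with $\nu$ and $\nu'$ finitely supported. Both sides vanish if $\nu\ne\nu'$, and they coincide if $\nu=\nu'=0$. If $\nu=\nu'\ne0$, the right-hand side vanishes and the left-hand side is $\int_\CC F_1G_1e^{-\ii t\,\nu\cdot\om}d\mu$. This tends to zero by item 3 of Theorem \ref{conj} and the Riemann--Lebesgue lemma.\qed

\begin{thebibliography}{99}\small
\bibitem{AM} M. Aizenman, S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).
\bibitem{A} V.I. Arnold, \emph{Proof of a theorem of A.N. Kolmogorov on the invariance of quasi-periodic motions under small perturbations of the Hamiltonian}, Russian Math. Surveys 18 (1963).
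\bibitem{BFG} J. Bernier, E. Faou, B. Gr\'ebert, \emph{Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations}, Ann. PDE 6 (2020).
\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, preprint (2024).
\bibitem{BP} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.
\bibitem{BCGP} L. Biasco, L. Corsi, G. Gentile, M. Procesi, \emph{Asymptotically full measure sets of almost-periodic solutions for the NLS equation}, preprint (2024).
\bibitem{B94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).
\bibitem{B00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000).
\bibitem{B00b} J. Bourgain, \emph{On diffusion in high-dimensional Hamiltonian systems and PDE}, J. Anal. Math. 80 (2000).
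\bibitem{B05} J. Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. 229 (2005).
\bibitem{C} H. Cong, \emph{The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation}, Math. Ann. 390 (2024).
\bibitem{EK} L.H. Eliasson, S.B. Kuksin, \emph{KAM for the nonlinear Schr\"odinger equation}, Ann. of Math. 172 (2010).
\bibitem{GT} B. Gr\'ebert, L. Thomann, \emph{Resonant dynamics for the quintic nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).
\bibitem{HK} G. Huang, S.B. Kuksin, \emph{KdV equation under periodic boundary conditions and its perturbations}, arXiv:1309.1597.
\bibitem{Kn} A. Knezevitch, \emph{Qualitative quasi-invariance of low regularity Gaussian measures for the 1d quintic nonlinear Schr\"odinger equation}, arXiv:2502.17094.
\bibitem{Ko} H. Koch, \emph{A renormalization group for Hamiltonians, with applications to KAM tori}, Ergodic Theory Dynam. Systems 19 (1999).
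\bibitem{KP} S.B. Kuksin, J. P\"oschel, \emph{Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation}, Ann. of Math. 143 (1996).
\bibitem{KS} S.B. Kuksin, A. Shirikyan, \emph{Randomly forced CGL equation: stationary measures and the inviscid limit}, J. Phys. A 37 (2004).
\bibitem{LRS} J.L. Lebowitz, H.A. Rose, E.R. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. 50 (1988).
\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{Transport of Gaussian measures by the flow of the nonlinear Schr\"odinger equation}, Math. Ann. 378 (2020).
\bibitem{Sy} M. Sy, \emph{Almost sure global well-posedness for the energy supercritical Schr\"odinger equations}, J. Math. Pures Appl. 154 (2021).
\bibitem{TL} Z. Tong, Y. Li, \emph{Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations}, arXiv:2610.22072.
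\bibitem{T} N. Tzvetkov, \emph{Quasi-invariant Gaussian measures for one dimensional Hamiltonian PDE's}, Forum Math. Sigma 3 (2015).
\bibitem{TV} N. Tzvetkov, N. Visciglia, \emph{Invariant measures and long-time behavior for the Benjamin--Ono equation}, Int. Math. Res. Not. (2014).
\bibitem{Z} P.E. Zhidkov, \emph{On an infinite sequence of invariant measures for the cubic nonlinear Schr\"odinger equation}, Int. J. Math. Math. Sci. 28 (2001).
\end{thebibliography}
\end{document}
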